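\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\title{Measure Equivalence Rigidity of Arbitrary Wreath Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\tG}{\widetilde{G}}
\newcommand{\tGa}{\widetilde{\Gamma}}
\newcommand{\ME}{\sim_{\mathrm{ME}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
We prove that a wreath product determines its acting group up to measure
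equivalence. Let $A$, $B$ be non-trivial countable groups and let $G$,
$\Gamma$ be infinite countable groups. If $A \wr G$ is measure equivalent to
$B \wr \Gamma$, then $G$ is measure equivalent to $\Gamma$, and
$\bigoplus_{\N} A$ is measure equivalent to $\bigoplus_{\N} B$. Nothing else
is assumed about the four groups. It follows that, for infinite amenable bases,
the wreath products are measure equivalent exactly when the acting groups are.
The proof combines a count of lamp configurations with an entropy estimate for
random walks on the coupling.
\end{abstract}

\maketitle

\section{Introduction}

Measured group theory asks which features of a countable group can be
recovered from its measure preserving actions. Its basic equivalence relation
is due to Gromov.

\begin{definition}[\cite{Gromov}]
An \textbf{ME coupling} of two countable groups is a non-zero standard measure
space $(\Sigma, \nu)$ with commuting, free, measure preserving actions of the
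two groups, each having a fundamental domain of finite measure. The ratio of
these two measures is the \textbf{index} of $\Sigma$. Groups which admit an ME
coupling are \textbf{measure equivalent}, and this relation is written $\ME$.
\end{definition}

A coupling can always be chosen ergodic, and two groups are measure equivalent
exactly when they have stably orbit equivalent free actions preserving a
probability measure (Furman \cite{Furman1, Furman2}). All infinite amenable
groups are measure equivalent to each other (Ornstein--Weiss \cite{OW}). Thus a
coupling need not respect normal subgroups or quotients, and amenable normal
subgroups are especially hard to locate.

The \textbf{wreath product} with \textbf{base} $A$ and \textbf{acting group}
$G$ is $A \wr G = (\bigoplus_G A) \rtimes G$, where $G$ shifts the
coordinates. Sako \cite{Sako} showed that, for amenable bases and certain
direct products $G$, the measure equivalence class of $A \wr G$ determines that
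of $G$. Other families of groups have been treated since. In this paper we
prove this for all non-trivial bases and all infinite acting groups.

\section{Main Results}

Throughout the paper, $A$, $B$ are non-trivial countable groups and $G$,
$\Gamma$ are infinite countable groups. We write
\[
 N = \textstyle\bigoplus_G A, \quad \tG = A \wr G = N \rtimes G, \qquad
 K = \bigoplus_\Gamma B, \quad \tGa = B \wr \Gamma = K \rtimes \Gamma .
\]

\subsection{Location of Subgroups}

We use Sako's way of comparing subgroups inside a coupling.

\begin{definition}[{\cite[Definition 2]{Sako}}]
Let $\Sigma$ be an ME coupling of $\tG$ with $\tGa$, and let $H \subset \tG$,
$\Lambda \subset \tGa$ be subgroups. A \textbf{partial embedding} of $H$ into
$\Lambda$ is a non-null $H \times \Lambda$-invariant subset of $\Sigma$ having
a $\Lambda$-fundamental domain of finite measure. We write
$H \preceq_\Sigma \Lambda$ when one exists.
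\end{definition}

Our first result says that every coupling matches at least one of the two
factors of the semidirect product.

\begin{theorem}[Section \ref{S:final}]\label{T:location}
Suppose that $\tG$ is non-amenable, and let $\Sigma$ be an ergodic ME coupling
of $\tG$ with $\tGa$. Then at least one of the following holds.
\begin{enumerate}
\item We have $N \preceq_\Sigma K$ and $K \preceq_\Sigma N$.
\item The bases $A$, $B$ are amenable, and some $G \times \Gamma$-invariant
subset of $\Sigma$ is a fundamental domain both for $N$ and for $K$. This
subset is an ME coupling of $G$ with $\Gamma$, of the same index as $\Sigma$.
\end{enumerate}
\end{theorem}

We do not know whether (1) always holds. Either alternative suffices for the
main theorem.

\subsection{Results on Wreath Products}

\begin{theorem}[Section \ref{S:final}]\label{T:main}
Let $A$, $B$ be non-trivial countable groups and let $G$, $\Gamma$ be infinite
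countable groups. If $A \wr G \ME B \wr \Gamma$, then $G \ME \Gamma$ and
$\bigoplus_\N A \ME \bigoplus_\N B$.
\end{theorem}

Neither hypothesis can be dropped. The group $\Z \wr \F_2$ is a wreath product
with trivial base, and also one with trivial acting group, while $\F_2$ is
measure equivalent neither to $\Z \wr \F_2$ nor to the trivial group.

The conclusion $G \ME \Gamma$ was known in several cases. For amenable bases
and torsion-free acting groups in the class $\mathcal{C}$, it follows from the
theorem of Monod and Shalom on quotients by amenable normal subgroups
\cite{MS}. Sako \cite[Theorem 7]{Sako} proved it for amenable bases when each
acting group is the direct product of a non-amenable exact group and an
infinite exact group. Chifan, Popa and Sizemore \cite{CPS} removed exactness
for ICC acting groups. They also treated ICC acting groups with property (T),
when both bases have the Haagerup property or both are ICC with property (T).
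(Their results allow permutational wreath products with finite stabilizers,
which we do not consider.) Ding and Drimbe \cite[Corollary F]{DD} treated
non-amenable bi-exact bases and non-amenable hyperbolic acting groups, and they
credit Ioana and Tucker-Drob with the case of four ICC hyperbolic groups. For
non-amenable bi-exact bases they also obtain $A \ME B$. By Theorem \ref{T:main}
and \cite[Theorem E]{DD}, that conclusion holds for all infinite acting groups
as well.

\subsection{Results on Classification}

Couplings between wreath products were constructed by Delabie, Koivisto, Le
Ma\^itre and Tessera \cite{DKLT} and by Tucker-Drob and Wr\'obel \cite{TW}.
With these, Theorem \ref{T:main} gives complete invariants.

\begin{corollary}\label{C:class}
Let $A$, $B$, $G$, $\Gamma$ be as in Theorem $\ref{T:main}$.
\begin{enumerate}
\item If $A$, $B$ are infinite and amenable, then $A \wr G \ME B \wr \Gamma$ if
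and only if $G \ME \Gamma$.
\item We have $(\bigoplus_\N A) \wr G \ME (\bigoplus_\N B) \wr \Gamma$ if and
only if $G \ME \Gamma$ and $\bigoplus_\N A \ME \bigoplus_\N B$.
\end{enumerate}
\end{corollary}

We do not obtain a converse for finite bases. In particular, we do not answer
the question in \cite{TW} whether $(\Z/2\Z) \wr G \ME (\Z/3\Z) \wr G$ for every
infinite $G$. The next corollary illustrates the hardest case of Theorem
\ref{T:main}, where the acting group has an infinite amenable normal subgroup
but has neither property (T) nor a direct product decomposition.

\begin{corollary}\label{C:iterated}
The groups $\F_2$, $\Z \wr \F_2$, $\Z \wr (\Z \wr \F_2)$,
$\Z \wr (\Z \wr (\Z \wr \F_2)), \dots$ lie in distinct measure equivalence
classes.
\end{corollary}

\subsection{The Method}

Non-amenable bases are handled in Section \ref{S:nonamenable} by a commutation
argument. For related results on von Neumann algebras, see Ioana \cite{Ioana}
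and Isono--Marrakchi \cite{IM}.

For amenable bases, we follow a random walk on $\tGa$ together with its image
in $\tG$ (Section \ref{S:walk}). After reducing to locally finite $B$, only
exponentially many lamp configurations can be reached over a given path in
$\Gamma$. We show that this nearly determines the endpoint in $G$. An entropy
computation then produces measures on $G$ which resemble a conjugation
invariant mean. If $K \not\preceq_\Sigma N$, these measures escape to infinity,
and they can replace the commuting subgroup in Sako's proof (Section
\ref{S:amenable}).

Several ideas are borrowed. Counting lamp configurations to bound the number of
positions goes back to Erschler \cite{Erschler}, and Lemma \ref{L:graph} is a
variant of the ball growing argument of Awerbuch and Peleg \cite{AP}. The
passage from small entropy to almost invariance is in the spirit of Kaimanovich
and Vershik \cite{KV}. The space $Z$ of Section \ref{S:walk} and the stationary
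chain on it are analogous to constructions in Zhao's proof that Bernoulli
crossed products of non-amenable groups have a unique Cartan subalgebra
\cite{Zhao}; no result of that paper is used. The map $\zeta$ of Section
\ref{S:wreath} comes from Brown and Ozawa \cite[Section 15.3]{BO}; see also
\cite{DKE} for wreath products without exactness. Section \ref{S:amenable} is a
spectral gap argument in the sense of Popa \cite{Popa}, modeled on its
extension to inner amenable groups by Ioana and Tucker-Drob \cite{TD}.

\section{Couplings and Measurable Embedding of Subgroups}

We fix an ME coupling $(\Sigma, \nu)$ of $\tG$ with $\tGa$, a
$\tGa$-fundamental domain $X$ and a $\tG$-fundamental domain $Y$, with
$\nu(Y) = 1$. Null sets are ignored. Each definition and statement has a mirror
image, in which the two groups are exchanged. An unadorned $\|\cdot\|$ is an
$\ell^1$-norm or a total variation norm. A family of maps from finite measure
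spaces to a countable set is \textbf{tight} if, for each $\epsilon > 0$, there
is a finite set whose complement has preimage of measure less than $\epsilon$
under every map of the family.

\subsection{Cocycles}

The cocycles $\alpha \colon \tG \times X \to \tGa$ and
$\beta \colon \tGa \times Y \to \tG$, and measure preserving actions on $X$ and
$Y$, are defined by
\[
 u \cdot x = \alpha(u,x) u x \in X, \qquad
 \lambda \cdot y = \beta(\lambda, y) \lambda y \in Y .
\]
For a subgroup $\Lambda \subset \tGa$, the map
$(x, \lambda\Lambda) \mapsto \Lambda \lambda^{-1} x$ identifies
$X \times \tGa/\Lambda$ with $\Lambda \backslash \Sigma$. The $\tG$-action
becomes $u(x, \lambda\Lambda) = (u \cdot x, \alpha(u,x) \lambda \Lambda)$. We
view elements of $L^1(\Lambda \backslash \Sigma)$ as maps
$X \to \ell^1(\tGa/\Lambda)$. A sequence $F_j$ of such maps is \textbf{almost
$H$-invariant} if
\[
 \int_X \| F_j(h \cdot x) - \alpha(h,x) F_j(x) \| \, d\nu(x) \to 0,
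 \qquad h \in H .
\]
If moreover $\|F_j(x)\|$ is uniformly bounded, then the sequence is bounded in
$L^2(\Lambda \backslash \Sigma)$ and its weak limit points are $H$-invariant.

\begin{lemma}\label{L:gap}
If $\Lambda$ is amenable, then the representation of $\tG$ on
$L^2(\Lambda \backslash \Sigma)$ is weakly contained in the regular
representation. If in addition $H \subset \tG$ is non-amenable, then every
almost $H$-invariant sequence $F_j \ge 0$ tends to $0$ in $L^1$.
\end{lemma}

\begin{proof}
Write $L^2(\Sigma) = L^2(\Lambda \backslash \Sigma) \otimes \ell^2 \Lambda$,
where $\tG$ acts on the second factor by translations depending on the point.
Tensoring with F{\o}lner vectors shows that $L^2(\Lambda \backslash \Sigma)$ is
weakly contained in $L^2(\Sigma)$, which is a multiple of the regular
representation. For the second assertion, apply the resulting spectral gap of
$H$ to the vectors $F_j^{1/2}$.
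\end{proof}

\begin{lemma}\label{L:transfer}
For each $\epsilon > 0$ there is $\delta > 0$ such that every $\tG$-invariant
function $\phi \colon \Sigma \to [0,1]$ with $\int_Y \phi < \delta$ satisfies
$\int_X \phi < \epsilon$.
\end{lemma}

\begin{proof}
We have $\int_X \phi = \int_Y \phi(y) \, |\tG y \cap X| \, d\nu(y)$, and the
weight $|\tG y \cap X|$ is integrable on $Y$.
\end{proof}

The same formula shows that a set of finite measure meets almost every
$\tG$-orbit in a finite set.

\subsection{Counting Orbits}

For a $\Lambda$-invariant set $\Omega \subset \Sigma$, let
$n_\Lambda(\Omega)(s)$ be the number of $\Lambda$-orbits in
$\Omega \cap \tGa s$. This is Sako's function valued measure. A
$\Lambda$-fundamental domain of $\Omega$ has measure
$\nu_\Lambda(\Omega) = \int_X n_\Lambda(\Omega) \, d\nu$. For instance,
\[
 n_K(\Omega)(s) = |\{\gamma \in \Gamma : \gamma s \in \Omega\}|, \qquad
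 n_\Gamma(\Omega)(s) = |\{k \in K : k s \in \Omega\}| .
\]

\begin{lemma}[cf.\ {\cite[Lemma 15]{Sako}}]\label{L:criterion}
The following are equivalent:
\begin{enumerate}
\item $H \preceq_\Sigma \Lambda$;
\item some $H \times \Lambda$-invariant set $\Omega$ satisfies
$0 < n_\Lambda(\Omega) < \infty$ on a non-null set;
\item $L^2(\Lambda \backslash \Sigma)$ has a non-zero $H$-invariant vector.
\end{enumerate}
In this case there is a partial embedding $\Omega$ with $n_\Lambda(\Omega)$
bounded.
\end{lemma}

\begin{proof}
If $\Omega$ is as in (2), then $\Omega \cap \{n_\Lambda(\Omega) \le M\}$ is a
partial embedding for large $M$. If $F$ is as in (3), then so is
$\{|F| > 1/M\}$. Clearly (1) implies (2) and (3).
\end{proof}

\begin{proposition}[Sako]\label{P:quotient}
Suppose that $\Sigma$ is ergodic, $N \preceq_\Sigma K$ and
$K \preceq_\Sigma N$. Then $G \ME \Gamma$ and $N \ME K$.
\end{proposition}

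\begin{proof}
The first assertion is \cite[Proposition 28]{Sako} for the normal subgroups $N$
and $K$. The second is implicit in its proof. On the $N \times K$-invariant
sets, the measures $\nu_K$ and $\nu_N$ are $G \times \Gamma$-invariant and have
the same null sets. By the hypotheses and ergodicity they are $\sigma$-finite,
and hence proportional. So every partial embedding of $N$ into $K$ is an ME
coupling.
\end{proof}

\section{Basic Properties of Wreath Products}\label{S:wreath}

We regard elements of $N$ as finitely supported functions $G \to A$, with
$(g a g^{-1})(i) = a(g^{-1} i)$. Each $u \in \tG$ is written uniquely as
$u = \bar{u} [u]$ with $\bar{u} \in G$ and $[u] \in N$. We call $[u]$ the lamp
configuration of $u$. We have
\begin{equation}\label{E:product}
 [uv](i) = [u](\bar{v} i) \, [v](i) .
\end{equation}
The same notation is used in $\tGa$, and $\bar\alpha$, $\bar\beta$ denote the
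projected cocycles. For $\lambda' = \lambda_1 \lambda \lambda_2^{-1}$, formula
\eqref{E:product} gives
\begin{equation}\label{E:twosided}
 [\lambda'](\bar\lambda_2 p)
 = [\lambda_1](\bar\lambda p) \, [\lambda](p) \, [\lambda_2](p)^{-1},
 \qquad p \in \Gamma .
\end{equation}

Fix proper, symmetric, integer valued length functions $|\cdot|$ on $\Gamma$
and on $B$. Define $\zeta(\lambda) \in \ell^1(\Gamma) = \ell^1(\tGa/K)$ by
\[
 \zeta(\lambda)(p) = \min(|p|, |\bar\lambda p|) + |[\lambda](p)|
 \quad \text{for } p \in \supp [\lambda],
\]
and by $\zeta(\lambda)(p) = 0$ elsewhere. Define
$\kappa(\lambda) = k^{-1} \Gamma \in \tGa/\Gamma$, where $k \in K$ is the
restriction of $[\lambda]$ to $\{p : |p| < |\bar\lambda|/2\}$.

\begin{lemma}\label{L:array}
Fix $\lambda_1, \lambda_2 \in \tGa$ and $\epsilon > 0$. There is a constant $C$
such that the following hold for all $\lambda \in \tGa$, with
$\lambda' = \lambda_1 \lambda \lambda_2^{-1}$.
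\begin{enumerate}
\item $\|\zeta(\lambda') - \lambda_2 \zeta(\lambda)\|
\le \epsilon \|\zeta(\lambda)\| + C$.
\item If $|\bar\lambda| > 2\|\zeta(\lambda)\| + C$, then
$\kappa(\lambda') = \lambda_2 \kappa(\lambda)$.
\end{enumerate}
Moreover, on each set $\{\|\zeta\| \le M\}$, the map $\kappa$ takes finitely
many values and the map $\lambda \mapsto \bar\lambda$ is finite-to-one.
\end{lemma}

\begin{proof}
Let $T$ be the set of $p$ at which one of the two outer factors in
\eqref{E:twosided} is non-trivial. The size of $T$, and the values of
$\min(|p|, |\bar\lambda p|)$ on $T$, are bounded independently of $\lambda$.
Replacing $(\lambda, p)$ by $(\lambda', \bar\lambda_2 p)$ changes this minimum
by at most $|\bar\lambda_1| + |\bar\lambda_2|$. Hence
$\zeta(\lambda')(\bar\lambda_2 p) - \zeta(\lambda)(p)$ is uniformly bounded,
and it vanishes outside $T \cup \supp[\lambda]$. Assertion (1) follows, because
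for every $r \ge 1$
\[
 |\supp[\lambda]| \le 2 \, |\{p : |p| \le r\}| + \|\zeta(\lambda)\|/r .
\]

If $\|\zeta(\lambda)\| \le M$, then $\lambda = k_1 \bar\lambda k_2$, where
$k_1, k_2 \in K$ are supported in the ball of radius $M$ and have values of
length at most $M$. If also $|\bar\lambda| > 2M$, the condition on supports
gives $\kappa(\lambda) = k_2^{-1}\Gamma$. This proves the last assertion. For
(2), take $M = \|\zeta(\lambda)\|$ and write
$\lambda_1 k_1 = k_1' \bar\lambda_1$ and
$k_2 \lambda_2^{-1} = \bar\lambda_2^{-1} k_2'$. The elements $k_1', k_2' \in K$
are supported in a ball whose radius exceeds $M$ by a constant, and
$\lambda' = k_1' \bar\lambda' k_2'$. So
$\kappa(\lambda') = (k_2')^{-1} \Gamma = \lambda_2 k_2^{-1} \Gamma$ as soon as
$|\bar\lambda| - 2M$ is large.
\end{proof}

\section{Location of Non-amenable Bases}\label{S:nonamenable}

This section proves the following.

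\begin{proposition}\label{P:nonamenable}
If $A$ is non-amenable, then $N \preceq_\Sigma K$.
\end{proposition}

We first exclude another location, by the argument of \cite[Lemma 45]{Sako}.

\begin{lemma}\label{L:notGamma}
We have $N \not\preceq_\Sigma \Gamma$.
\end{lemma}

\begin{proof}
Suppose that $\Omega$ is a partial embedding of $N$ into $\Gamma$ with
$n_\Gamma(\Omega)$ bounded. Then so is $g\Omega$ for every $g \in G$. For
$e \neq k \in K$, the group $\Gamma \cap k \Gamma k^{-1}$ preserves $\supp k$,
so it is finite. Hence $g\Omega \cap k g'\Omega$ meets the $\tGa$-orbits in
sets of bounded size, and it has finite measure. Being invariant under the
infinite group $N$, it is null. Thus the $\tG$-invariant set $G\Omega$ has
infinitely many disjoint translates $k G \Omega$. This contradicts
$\nu(Y) < \infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:nonamenable}]
Assume $N \not\preceq_\Sigma K$. We show that $N$ is amenable.

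\emph{Step 1.} We claim that there are $a_j \in N$, whose supports leave every
finite subset of $G$, such that $|\bar\alpha(a_j, \cdot)| \to \infty$ in
measure.

If $H \not\preceq_\Sigma K$, then by Lemma \ref{L:criterion} the closed convex
hull of the $H$-orbit of $1_{X \times \{e\}}$ in $L^2(X \times \Gamma)$
contains $0$. Pairing with $1_{X \times D}$ for finite $D \subset \Gamma$, we
find $h_j \in H$ with $|\bar\alpha(h_j, \cdot)| \to \infty$ in measure. So it
suffices to prove $N_T \not\preceq_\Sigma K$ for each finite $T \subset G$,
where $N_T = \bigoplus_{G \setminus T} A$.

Otherwise there is a non-zero $N_T$-invariant $F \ge 0$ in
$L^1(X \times \Gamma)$. Since $N_T$ is normal in $N$, we may replace $F$ by a
weighted sum of its $N$-translates, so that $V = \{x : F(x) \neq 0\}$ is
$N$-invariant. For $a \in N_T$ and $x \in V$, the element $\bar\alpha(a,x)$
carries the finite set of maximum points of $F(x)$ onto that of $F(a \cdot x)$.
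Hence the maps $\bar\alpha(a, \cdot)$, $a \in N_T$, are tight on $V$. Using
$gF$, we get the same for $N_{gT}$ on $g \cdot V$. By recurrence, there is
$g \in G$ with $gT \cap T = \emptyset$ and $\nu(V \cap g \cdot V) > 0$. Since
$N = N_T N_{gT}$, the maps $\bar\alpha(a, \cdot)$, $a \in N$, are tight on the
$N$-invariant set $V \cap g \cdot V$. This contradicts the previous paragraph
for $H = N$, and the claim follows.

Put $c_j(x) = \alpha(a_j, x)$. Each $a \in N$ commutes with $a_j$ for large
$j$, and then
\begin{equation}\label{E:commute}
 c_j(a \cdot x) = \alpha(a, a_j \cdot x) \, c_j(x) \, \alpha(a,x)^{-1} .
\end{equation}
The distributions of the two outer factors do not depend on $j$.

\emph{Step 2.} Choose $M_j \to \infty$ with $|\bar c_j| / M_j \to \infty$ in
measure. By \eqref{E:commute} and Lemma \ref{L:array}, the maps
\[
 x \mapsto \bigl(1 - \|\zeta(c_j(x))\| / M_j\bigr)^+ \, \delta_{\kappa(c_j(x))}
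\]
form an almost $N$-invariant sequence in $L^1(\Gamma \backslash \Sigma)$. By
Lemma \ref{L:notGamma}, they tend to $0$ weakly in $L^2$. Since $\kappa$ takes
finitely many values on $\{\|\zeta\| \le M\}$, we get
$\|\zeta(c_j)\| \to \infty$ in measure. Put
$f_j = \zeta(c_j)/\|\zeta(c_j)\|$, with the value $\delta_e$ where the
denominator vanishes. By Lemma \ref{L:array} (1), the maps
$f_j \colon X \to \mathrm{Prob}(\Gamma)$ are almost $N$-invariant.

\emph{Step 3.} For a finite set $D \subset \Gamma$, put
$\psi_D(\lambda, p) = ([\lambda]|_{pD})^{-1} p \in \tGa$. By
\eqref{E:twosided},
\[
 \psi_D(\lambda_1 \lambda \lambda_2^{-1}, \bar\lambda_2 p)
 = \lambda_2 \psi_D(\lambda, p)
\]
whenever $\supp[\lambda_2] \subset pD$ and
$\bar\lambda p D \cap \supp[\lambda_1] = \emptyset$. Let
$F(x) \in \mathrm{Prob}(\tGa)$ be the image of $f_j(x)$ under
$\psi_D(c_{j'}(x), \cdot)$. Given finitely many $a \in N$, take first $j$, then
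$D$, and then $j'$ large. For the factorization \eqref{E:commute} of
$c_{j'}(a \cdot x)$, the two conditions then hold outside a set of pairs
$(x,p)$ of arbitrarily small mass, where $p$ is distributed by $f_j(x)$. So
$F(a \cdot x)$ is arbitrarily close to $\alpha(a,x) F(x)$ in $L^1$. By Lemma
\ref{L:gap} with $\Lambda = \{e\}$, the group $N$ is amenable.
\end{proof}

\section{Random Walks on a Coupling}\label{S:walk}

In this section and the next, $A$, $B$ are amenable and $G$, $\Gamma$ are
non-amenable. We aim at Proposition \ref{P:eta}, whose statement uses a
transport distance. For $\eta, \eta' \in \ell^1(G)_+$ and a finite set
$D \subset G$, put
\[
 W_D(\eta, \eta') = \inf \Bigl\{
 \Bigl\| \eta - \sum_{d \in D} \theta_d \Bigr\|
 + \Bigl\| \eta' - \sum_{d \in D} d\theta_d \Bigr\| :
 \theta_d \in \ell^1(G)_+ \Bigr\},
\]
where $(d\theta)(t) = \theta(d^{-1}t)$. This function is convex, $1$-Lipschitz
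in each variable, decreasing in $D$, and invariant under simultaneous right
translation. It lies between $|\|\eta\| - \|\eta'\||$ and
$\|\eta\| + \|\eta'\|$. For maps $\Psi, \Psi'$ from $G$ to the unit ball of an
$\ell^1$-space, the definition gives
\begin{multline}\label{E:transport}
 \Bigl\| \sum_t \eta'(t) \Psi'(t) - \sum_t \eta(t) \Psi(t) \Bigr\| \\
 \le 3 W_D(\eta, \eta')
 + \sum_t \eta(t) \max_{d \in D} \|\Psi'(dt) - \Psi(t)\| .
\end{multline}

\begin{proposition}\label{P:eta}
There are measurable maps $\eta_j \colon \Sigma \to \ell^1(G)_+$ with the
following properties.
\begin{enumerate}
\item $\eta_j(us)(t) = \eta_j(s)(t\bar{u})$ for $u \in \tG$. Moreover
$\|\eta_j(s)\| \le 4$ and $\int_Y \|\eta_j\| \, d\nu = 1$.
\item $\int_Y \sum_t \eta_j(y)(t) \, 1_\Omega(ty) \, d\nu(y)
\le 4 \nu(\Omega \cap Y)$ for every $N \times K$-invariant $\Omega \subset \Sigma$.
\item $\int_Y \|\eta_j(ky) - \eta_j(y)\| \, d\nu(y) \to 0$ for every $k \in K$.
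\item $\inf_D \limsup_j \int_Y W_D(\eta_j(y), \eta_j(\gamma y)) \, d\nu(y) = 0$
for every $\gamma \in \Gamma$.
\end{enumerate}
\end{proposition}

It suffices to prove this for locally finite $B$. Indeed, let $B$ be infinite
and put $B' = \bigoplus_\N \Z/2\Z$. By \cite{OW}, the groups $B$ and $B'$ have
free measure preserving actions with the same orbits on a probability space
$V_0$. The natural actions of $\tGa$ and $B' \wr \Gamma = K' \rtimes \Gamma$ on
$V = V_0^\Gamma$ are free and agree on $\Gamma$, and $K$, $K'$ have the same
orbits. On $\Sigma \times V$, let $\tG$ act on the first factor and let $\tGa$
act diagonally. Let $\lambda' \in B' \wr \Gamma$ act at $(s,v)$ as the unique
$\lambda \in \tGa$ with $\lambda v = \lambda' v$. We obtain an ME coupling of
$\tG$ with $B' \wr \Gamma$. The maps $\eta_j$ for this coupling also satisfy
(3) for $k \in K$, since $k$ acts by an element of $K'$ over each piece of a
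countable partition of $V$. By convexity, their integrals over $V$ satisfy
(1)--(4) on $\Sigma$.

For the rest of this section, $B$ is locally finite.

\subsection{Counting Lamp Configurations}

\begin{lemma}\label{L:graph}
Consider a graph with at most $b^R$ vertices, where $b \ge 1$ and $R$ is a
positive integer. Suppose that each vertex $v$ carries a function $f_v$ on a
set $I$, and that the sets $\Delta(v,v') = \{i : f_v(i) \neq f_{v'}(i)\}$ have
size at most $d$ for adjacent $v, v'$. Then there are sets $L(v) \subset I$ of
size at most $6R^2 b d$ such that $\Delta(v,v') \subset L(v) \cup L(v')$ for
adjacent $v,v'$. They are defined canonically from $b$, $R$, the graph and
$\Delta$.
\end{lemma}

\begin{proof}
Let $V_r(v)$ be the ball of radius $r$ around $v$. Put $i$ in $L(v)$ if, for
some $r \le 2R$, a proportion at least $1/(2b)$ of the vertices $w \in V_r(v)$
satisfy $i \in \Delta(v,w)$. Since $|\Delta(v,w)| \le rd$ on $V_r(v)$, we have
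$|L(v)| \le \sum_{r \le 2R} 2brd \le 6R^2bd$.

Let $v, v'$ be adjacent and let $i \in \Delta(v,v')$. The bound on the number
of vertices gives $r \le 2R-2$ with $|V_{r+2}(v)| \le b |V_r(v)|$. Each
$w \in V_r(v)$ satisfies $i \in \Delta(v,w)$ or $i \in \Delta(v',w)$. If the
first holds for at least half of them, then $i \in L(v)$. Otherwise
$i \in L(v')$, because $V_r(v) \subset V_{r+1}(v') \subset V_{r+2}(v)$.
\end{proof}

Consequently, once the projection of a path to $\Gamma$ is known, every lamp of
$\tG$ which differs between its endpoints appears on a short list attached to
one of them.

\begin{lemma}\label{L:lists}
Let $S \subset \tGa$ and $E \subset \tG$ be finite, and let $\delta > 0$. For
all large $n$ and all $w \in \Gamma^n$, there are measurable maps $L_w$, $L_w'$
from $Y$ to the subsets of $G$ of size at most $e^{\delta n}$ with the
following property. If $\lambda = \lambda_n \cdots \lambda_1$ with
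$\lambda_m \in S$ and $\bar\lambda_m = w_m$, and if $v = \beta(\lambda, y)$
lies in $E^n$, then
\[
 \supp[v] \subset L_w(y) \cup \bar{v}^{-1} L_w'(\lambda \cdot y) .
\]
\end{lemma}

\begin{proof}
The values of the lamp configurations of elements of $S$ generate a finite
subgroup $B_0 \subset B$. Let $T$ be the union of their supports. Put
\[
 \gamma = w_n \cdots w_1, \qquad
 U = \textstyle\bigcup_{m=1}^n (w_{m-1} \cdots w_1)^{-1} T, \qquad
 K_w = \bigoplus_U B_0 .
\]
By \eqref{E:product}, every $\lambda$ as in the statement lies in $\gamma K_w$.
There is a constant $C$, depending only on $S$ and $E$, such that
$2|K_w| \le e^{Cn}$ and $|\supp[v]| \le Cn$ for $v \in E^n$.

For $s \in \Sigma$, let $\rho(s) \in \tG$ be the element with $\rho(s)s \in Y$.
Let $\Delta(s,s') \subset G$ be the set where $[\rho(s)]$ and $[\rho(s')]$
differ. Then $\Delta(y, \lambda y) = \supp[\beta(\lambda,y)]$ for $y \in Y$,
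and \eqref{E:product} gives $\Delta(us, us') = \bar{u} \Delta(s,s')$ for
$u \in \tG$.

Make $\Sigma \times \{0,1\}$ into a graph by joining $(s,0)$ to $(\lambda s,1)$
whenever $\lambda \in \gamma K_w$ and $|\Delta(s, \lambda s)| \le Cn$. This
graph is $\tG$-invariant, and its components have at most $2|K_w|$ vertices.
Apply Lemma \ref{L:graph} to each component, with $b = e^{\delta n/2}$ and
$R = \lceil 2C/\delta \rceil$. For large $n$, the resulting sets $L(s,0)$ and
$L(s,1)$ have size at most $e^{\delta n}$. Being canonical, they are measurable
and $\tG$-equivariant. Put $L_w(y) = L(y,0)$ and $L_w'(y) = L(y,1)$. The
assertion follows from $\lambda y = v^{-1}(\lambda \cdot y)$.
\end{proof}

\subsection{Two Markov Chains}

Let $z \colon \Sigma \to Z$ be the map to the space of ergodic components of
$N \times K$. Thus $Z$ is a standard Borel space with an action of
$G \times \Gamma$, the map $z$ is equivariant, and the $N \times K$-invariant
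measurable functions are the functions of $z$. Let $\sigma$ be the image of
$\nu|_Y$; it need not be invariant. The \textbf{label} of a step from $y$ to
$\lambda \cdot y$ is $h = (\bar\beta(\lambda,y), \bar\lambda) \in G \times \Gamma$.
It satisfies $z(\lambda \cdot y) = h z(y)$.

Fix a symmetric, finitely supported probability measure $\mu$ on $\tGa$ with
$\mu(e) > 0$, whose norm in the regular representation is at most $1/4$. Let
$\bar\mu$ be its image on $\Gamma$. For $(y, \lambda)$ distributed by
$\nu|_Y \times \mu$, let $\pi_z$ be the conditional law of the label given
$z(y) = z$. We choose a version such that, for every $z \in Z$,
\[
 \pi_z(g, \gamma) = \bar\mu(\gamma) \, \pi_z(g \mid \gamma), \qquad
 \pi_z(e,e) \ge \mu(e),
\]
where each $\pi_z(\cdot \mid \gamma)$ is a probability measure on $G$. Since
$\mu$ is symmetric, the measure $\sigma \otimes \pi = \sigma(dz) \pi_z(h)$ is
invariant under $(z,h) \mapsto (hz, h^{-1})$. So $\pi$ defines a reversible
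Markov chain $z_m = h_m z_{m-1}$ on $(Z, \sigma)$. We write
$h_m = (g_m, \gamma_m)$ and let $\QQ_n$ be the law of $(z_0, h_1, \dots, h_n)$.
Under $\QQ_n$, the $\gamma_m$ have law $\bar\mu$ and are independent of each
other and of $z_0$.

Lemma \ref{L:lists} needs bounded cocycles, so we approximate this chain by a
second one. A \textbf{kernel} on $Y_0 \subset Y$ is a measurable family of
probability measures $P(y, \cdot)$ on $\tGa$, $y \in Y_0$, such that
$P(y,\lambda) > 0$ implies $\lambda \cdot y \in Y_0$ and
$P(\lambda \cdot y, \lambda^{-1}) = P(y, \lambda)$. It is \textbf{bounded} if
the pairs $(\lambda, \beta(\lambda,y))$ with $P(y,\lambda) > 0$ form a finite
set. We write $P_y$ for the law of the label of a step from $y$, and $\nu_0$
for the normalized restriction of $\nu$ to $Y_0$. A kernel acts as a
self-adjoint contraction on $L^2(Y_0)$, and also on $L^2(Y_0 \times G)$ by
\[
 (PF)(y,g) = \sum_\lambda P(y,\lambda) \,
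 F(\lambda \cdot y, \bar\beta(\lambda,y) g) .
\]
We denote relative entropy by $\KL$ and Shannon entropy by $\Ent$.

\begin{lemma}\label{L:kernel}
For each $\epsilon > 0$, there is a bounded kernel $P$ on a set $Y_0$ with
$\nu(Y_0) \ge 1/2$, such that $P$ has norm at most $11/12$ on
$L^2(Y_0 \times G)$ and
\[
 \int \KL(P_y \,\|\, \pi_{z(y)}) \, d\nu_0(y) \le \epsilon .
\]
\end{lemma}

\begin{proof}
Let $0 < \epsilon_0 < 1/6$. Choose a finite symmetric set $E \subset \tG$ which
contains $\beta(\lambda,y)$ with $(\nu|_Y \times \mu)$-probability at least
$1 - \epsilon_0$. For $V \subset Y$, put
\[
 d_V(y) = \mu\{\lambda : \beta(\lambda,y) \in E, \ \lambda \cdot y \in V\},
 \qquad \mathcal{E}(V) = \int_V d_V \, d\nu .
\]
Let $V_0 = Y$, $V_{j+1} = \{y \in V_j : d_{V_j}(y) \ge 1/3\}$ and
$Y_0 = \bigcap_j V_j$. Then $d_{Y_0} \ge 1/3$ on $Y_0$. By symmetry,
$\mathcal{E}(V_j) - \mathcal{E}(V_{j+1}) \le \frac23 \nu(V_j \setminus V_{j+1})$.
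Hence
\[
 \nu(Y_0) \ge \mathcal{E}(Y_0) \ge 1 - \epsilon_0 - \tfrac23 (1 - \nu(Y_0)),
\]
so both $\nu(Y_0)$ and $\mathcal{E}(Y_0)$ are at least $1 - 3\epsilon_0$.

Define a bounded kernel $P^0$ on $Y_0$ as follows. Draw $\lambda$ from $\mu$,
keep it if $\beta(\lambda,y) \in E$ and $\lambda \cdot y \in Y_0$, and
otherwise replace it by $e$. On $L^2(Y_0 \times G)$, the steps which are kept
give an operator dominated by the action of $\mu$ on
$L^2(Y \times G) = L^2(N \backslash \Sigma)$. Its norm is at most $1/4$, by the
mirror of Lemma \ref{L:gap}. The other steps give multiplication by
$1 - d_{Y_0} \le 2/3$. So $P^0$ has norm at most $11/12$.

Let $\widehat{P}_z$ be the conditional expectation of $P^0_y$ given $z(y) = z$,
under $\nu_0$. The joint law of $z(y)$ and the label of a $P^0$-step arises
from $\sigma \otimes \pi$ by deleting mass at most $3\epsilon_0$, adding mass at
most $3\epsilon_0$ at the trivial label, and dividing by $\nu(Y_0)$. The added
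part is dominated by $\sigma$. Thus the density of this law with respect to
$\sigma \otimes \pi$ is at most $2 + 2/\mu(e)$, and it tends to $1$ in $L^1$ as
$\epsilon_0 \to 0$. Its relative entropy therefore tends to $0$. We fix
$\epsilon_0$ so that
$\int \KL(\widehat{P}_{z(y)} \| \pi_{z(y)}) \, d\nu_0 \le \epsilon/2$.

Next take a symmetric probability measure on $K$ with full support and with mass
at least $1/2$ at $e$. Draw $k$ from it, keep it if $\beta(k,y) \in N$ and
$k \cdot y \in Y_0$, and otherwise replace it by $e$. This kernel is positive
semidefinite on $L^2(Y_0)$. Its fixed vectors extend to $N \times K$-invariant
functions on $\Sigma$, so they are exactly the functions of $z$. Its powers
therefore converge strongly to the conditional expectation given $z$. Take a
high power, and replace by $e$ each step for which $(k, \beta(k,y))$ lies
outside a large finite symmetric set. We obtain bounded kernels $R$, all of
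whose labels are trivial, which approximate this conditional expectation
strongly.

Let $P = R P^0 R$. This is a bounded kernel of norm at most $11/12$ on
$L^2(Y_0 \times G)$. The function $y \mapsto P_y$ is the image of
$y \mapsto P^0_y$ under $R$, and its conditional expectation is
$\widehat{P}_z$. Hence
\[
 \int \KL(P_y \| \pi_{z(y)}) \, d\nu_0
 \le \frac{\epsilon}{2}
 + \int \bigl( \Ent(\widehat{P}_{z(y)}) - \Ent(P_y) \bigr) \, d\nu_0 .
\]
The labels range over a finite set independent of $R$. So the last integral is
at most $\epsilon/2$ for a suitable $R$.
\end{proof}

\subsection{Predicting the Endpoint}

Fix $0 < \delta < 1/10$, and take $P$ from Lemma \ref{L:kernel} with
$\epsilon = \delta^2$. Let $\PP_n$ be the law of a path
$\tau = (y_0, \lambda_1, \dots, \lambda_n)$ of $P$ started from $\nu_0$. We
write $y_m = \lambda_m \cdot y_{m-1}$, denote the labels by
$h_m = (g_m, \gamma_m)$, and put
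\[
 u(\tau) = \beta(\lambda_n \cdots \lambda_1, y_0), \qquad
 \vec\gamma = (\gamma_1, \dots, \gamma_n), \qquad \vec h = (h_1, \dots, h_n).
\]
Thus $\bar{u}(\tau) = g_n \cdots g_1$. The \textbf{reversal}
$\tau \mapsto (y_n, \lambda_n^{-1}, \dots, \lambda_1^{-1})$ preserves $\PP_n$
and inverts $u(\tau)$. Define
\[
 f(\tau) = \frac{\PP_n(\vec h \mid y_0)}{\QQ_n(\vec h \mid z(y_0))}, \qquad
 q(\tau) = \QQ_n\bigl(\bar{u}(\tau) \mid z(y_0), \vec\gamma \bigr) .
\]
That is, $q(\tau)$ is the probability that the first chain, given the same
initial point in $Z$ and the same $\Gamma$-labels, has the same product of
$G$-labels as $\tau$.

\begin{lemma}\label{L:predict}
For all large $n$, with $\PP_n$-probability at least $1/2$, both $\tau$ and its
reversal satisfy $f \le e^{\delta n}$ and $q \ge e^{-4\delta n}$.
\end{lemma}

\begin{proof}
Call $\tau$ \emph{regular} if it and its reversal satisfy $f \le e^{\delta n}$.
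The point $z(y_{m-1})$ is determined by $y_0, h_1, \dots, h_{m-1}$. So the
chain rule and convexity of relative entropy give
$\int \log f \, d\PP_n \le n\delta^2$. The negative part of $\log f$ has
integral at most $1$. By Markov's inequality, $\tau$ is regular with
probability at least $1 - 2\delta - o(1)$.

Call $\tau$ \emph{bad} if it is regular and $q(\tau) < e^{-4\delta n}$. It
suffices to show that the probability of a bad path tends to $0$. Suppose
instead that it is at least $3c > 0$ along a subsequence. We will join two bad
paths by a step which changes a lamp that neither path changes.

\emph{Step 1: choice of lamps.} Choose a finite set $T \subset \tGa$ with
$\nu_0(Y_0 \setminus TX) \le c$. Put $c_1 = c/(2|T|)$ and fix an integer
$J \ge 2\nu(X)^2/c_1^2$.

The norm bound on $P$ shows that the law of $g_m \cdots g_1$ has $\ell^2$-norm
at most $(11/12)^m$. So the expected number of visits of this process to
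$g \in G$ is square summable in $g$, and tends to $0$ as $g \to \infty$. Since
$P$ is bounded, \eqref{E:product} implies that the probability of
$[u(\tau)](i) \neq e$ tends to $0$ as $i \to \infty$, uniformly in $n$. By
reversal, the same holds for $u(\tau)^{-1}$. We can therefore fix distinct
$i_1, \dots, i_J \in G$ so that the set
\[
 \mathcal{B}_n = \{\tau \text{ bad} :
 [u(\tau)^{-1}](i_j) = e \text{ for } 1 \le j \le J\}
\]
has probability at least $2c$. Choose $a_j \in N$ with $\supp a_j = \{i_j\}$.

\emph{Step 2: joining two paths.} Put
$\theta_n(y) = \PP_n(\mathcal{B}_n \mid y_n = y)$, and extend $\theta_n$ by
zero from $Y_0$ to $\Sigma$. For some $l \in T$, the function
$\phi(x) = \theta_n(lx)$ has integral at least $c_1$ over $X$. By the
Cauchy--Schwarz inequality,
\[
 \int_X \Bigl( \sum_{j=1}^J \phi(a_j \cdot x) \Bigr)^2 d\nu(x)
 \ge \frac{J^2 c_1^2}{\nu(X)} .
\]
The diagonal terms contribute at most $J\nu(X)$, which is at most half of the
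right hand side. Hence some $a = a_{j'} a_j^{-1}$ with $j \neq j'$ satisfies
$\int_X \phi(x) \phi(a \cdot x) \, d\nu \ge c_1^2/(2\nu(X))$. Note that
$l(a \cdot x) = a \lambda (lx)$ with $\lambda = l \alpha(a,x) l^{-1}$. There
are finitely many possible $a$ and $l$, and $\alpha(a,\cdot)$ takes finitely
many values outside a set of small measure. Passing to a further subsequence,
we get $a$, $\lambda$ and $c_2 > 0$, independent of $n$, such that
\[
 \int \theta_n(y) \, \theta_n(a \lambda y) \, d\nu_0(y) \ge c_2 .
\]
Define a measure on pairs of paths $(\tau, \tau')$ by
\[
 \mathbb{M} = \int_{\{y \,:\, a\lambda y \in Y_0\}}
 \PP_n(\cdot \mid y_n = y) \otimes \PP_n(\cdot \mid y_n = a\lambda y) \,
 d\nu_0(y) .
\]
Both marginals are dominated by $\PP_n$, and
$\mathbb{M}(\mathcal{B}_n \times \mathcal{B}_n) \ge c_2$.

Given such a pair, follow $\tau$, then the step $\lambda$, and then the
reversal of $\tau'$. This path runs from $y_0$ to $y_0'$ and has cocycle value
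$v = (u')^{-1} a u$, where $u = u(\tau)$ and $u' = u(\tau')$. Its word
$w \in \Gamma^{2n+1}$ depends only on $\vec\gamma$ and $\vec\gamma'$. Fix
$i \in \supp a$. On $\mathcal{B}_n \times \mathcal{B}_n$, formula
\eqref{E:product} gives
\[
 [v](\bar{u}^{-1} i) = [(u')^{-1}](i) \; a(i) \; [u^{-1}](i)^{-1} = a(i) \neq e .
\]
Lemma \ref{L:lists}, used with $\delta/3$, gives lists of size at most
$e^{\delta n}$ such that
\begin{equation}\label{E:alternative}
 \bar{u}^{-1} i \in L_w(y_0) \quad \text{or} \quad
 (\bar{u}')^{-1} i \in L_w'(y_0') .
\end{equation}

\emph{Step 3: the contradiction.} We estimate the part of
$\mathcal{B}_n \times \mathcal{B}_n$ where the first alternative holds. Given
$\tau$, the reversal of $\tau'$ is a path of $P$ with a prescribed initial
point. Hence the conditional probability that $\tau'$ is regular and has a
given word $\vec\gamma'$ is at most
$e^{\delta n} \bar\mu^{\otimes n}(\vec\gamma')$. For fixed $\vec\gamma'$, the
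first alternative confines $\bar{u}$ to a set of size at most $e^{\delta n}$
determined by $y_0$ and $\vec\gamma$. A bad path has $f \le e^{\delta n}$ and
$q < e^{-4\delta n}$, so
\[
 \PP_n\bigl(\tau \text{ is bad and } \bar{u}^{-1} i \in L_w(y_0)\bigr)
 \le e^{\delta n} \cdot e^{\delta n} \cdot e^{-4\delta n} .
\]
Summing over $\vec\gamma'$, we see that this part has measure at most
$e^{-\delta n}$. The second alternative in \eqref{E:alternative} is estimated
in the same way, with the two paths exchanged. Thus $c_2 \le 2e^{-\delta n}$,
which fails for large $n$.
\end{proof}

\subsection{Pairs of Paths with a Common Endpoint}

\begin{proof}[Proof of Proposition \ref{P:eta}]
Keep $\mu$ and $\delta$ as above, and take $n$ large. Condition $\PP_n$ on the
event of Lemma \ref{L:predict}, and let $\VV$ be the resulting law of
$(z(y_0), h_1, \dots, h_n)$. Then $\VV$ is invariant under reversal, and each
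$z_m$ has law at most $4\sigma$. The density $F = d\VV/d\QQ_n$ is at most
$4e^{\delta n}$, and $q \ge e^{-4\delta n}$ holds $\VV$-almost everywhere.

Let $\VV^{(2)}$ be the law of two $\VV$-paths which share the data
$(z_0, \vec\gamma, g_n \cdots g_1)$ and are conditionally independent given
these data. The data of a path and those of its reversal determine each other.
So $\VV^{(2)}$ is invariant under simultaneous reversal. Let $\QQ^{(2)}$ be the
law of two $\QQ_n$-paths which share only $(z_0, \vec\gamma)$ and are
conditionally independent given these. Marking the second path by primes, put
\[
 t_m = (g_m' \cdots g_1')(g_m \cdots g_1)^{-1}, \quad \text{so that} \quad
 z_m' = t_m z_m .
\]
Under $\QQ^{(2)}$, the process $(z_m, t_m)$ is a Markov chain. From $(z,t)$ it
takes the step $(\gamma, g, d)$, leading to $((g,\gamma)z, dtg^{-1})$, with
probability
\[
 \Pi_{z,t}(\gamma, g, d) = \pi_z(g,\gamma) \, \pi_{tz}(d \mid \gamma) .
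\]

Let $\widehat{F}$ be the $\QQ_n$-conditional expectation of $F$ given
$(z_0, \vec\gamma, g_n \cdots g_1)$. Then
\[
 \frac{d\VV^{(2)}}{d\QQ^{(2)}}(\tau, \tau')
 = \frac{F(\tau) F(\tau')}{\widehat{F}(\tau) \, q(\tau)} \, 1_{\{t_n = e\}} .
\]
The integral $\int \log \widehat{F} \, d\VV$ is a relative entropy, so it is
non-negative. Therefore
\[
 \KL(\VV^{(2)} \| \QQ^{(2)}) \le 2\log(4e^{\delta n}) + 4\delta n \le 7\delta n .
\]
Let $\mathfrak{M}$ be the law of $(z_{m-1}, t_{m-1}; \gamma_m, g_m, g_m')$
under $\VV^{(2)}$, with $m$ uniform in $\{1, \dots, n\}$. Let $\mathfrak{m}$ be
its marginal on $Z \times G$. The chain rule and convexity give
$\KL(\mathfrak{M} \| \mathfrak{m} \otimes \Pi) \le 7\delta$, so
$\|\mathfrak{M} - \mathfrak{m} \otimes \Pi\| \le 4\sqrt\delta$ by Pinsker's
inequality. Since $t_n = e$, reversal replaces $t_m$ by $t_{n-m}$. Hence
$\mathfrak{M}$ is invariant under the involution
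\[
 \iota(z,t;\gamma,g,d) = ((g,\gamma)z, \, dtg^{-1}; \, \gamma^{-1}, g^{-1}, d^{-1}),
\]
and $\iota$ moves $\mathfrak{m} \otimes \Pi$ by at most $8\sqrt\delta$ in norm.

The images of $\mathfrak{m}$ under $(z,t) \mapsto z$ and $(z,t) \mapsto tz$ are
both at most $4\sigma$. Write $\mathfrak{m} = \sigma(dz) \xi_z(t)$, and define
$\eta(uy)(t) = \xi_{z(y)}(t\bar{u})$ for $u \in \tG$ and $y \in Y$. Then $\eta$
has properties (1) and (2).

The product of $\sigma \otimes \pi$ with the counting measure in $(t,d)$ is
$\iota$-invariant, and $\mathfrak{m} \otimes \Pi$ has density
$\xi_z(t) \pi_{tz}(d \mid \gamma)$ with respect to it. If the step from $y$ to
$\lambda \cdot y$ has label $(g,\gamma)$, then
$\xi_{(g,\gamma)z(y)}(dtg^{-1}) = \eta(\lambda y)(dt)$. Recall also that
$\sigma \otimes \pi$ is the image of $\nu|_Y \times \mu$. For each
$\lambda \in \supp\mu$, with $\gamma = \bar\lambda$, we conclude that
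\begin{multline}\label{E:balance}
 \int_Y \sum_{t,d} \bigl| \eta(y)(t) \, \pi_{tz(y)}(d \mid \gamma) \\
 - \eta(\lambda y)(dt) \, \pi_{(dt,\gamma)z(y)}(d^{-1} \mid \gamma^{-1}) \bigr|
 \, d\nu(y) \le \frac{8\sqrt\delta}{\mu(\lambda)} .
\end{multline}

Now assume that $\mu$ is supported in $K \cup \Gamma$. For $\lambda = k \in K$,
keeping only the terms with $d = e$ gives
\begin{equation}\label{E:K}
 \int_Y \|\eta(ky) - \eta(y)\| \, d\nu \le \frac{8\sqrt\delta}{\mu(k)\mu(e)} .
\end{equation}
For $\lambda = \gamma \in \Gamma \setminus \{e\}$, put
$\theta_d(t) = \eta(y)(t) \, \pi_{tz(y)}(d \mid \gamma)$. Then
$\sum_{d \in G} \theta_d = \eta(y)$, and \eqref{E:balance} bounds the integral
of $\|\sum_{d \in G} d\theta_d - \eta(\gamma y)\|$. Moreover, the integral of
$\sum_{d \notin D} \|\theta_d\|$ is at most
$4 \int \pi_z(G \setminus D \mid \gamma) \, d\sigma(z)$. Since $\gamma$ is the
only element of $\supp\mu$ which projects to $\gamma$, we get
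\begin{equation}\label{E:Gamma}
 \int_Y W_D(\eta(y), \eta(\gamma y)) \, d\nu
 \le \frac{8\sqrt\delta}{\mu(\gamma)}
 + 8 \, \nu\{y \in Y : \bar\beta(\gamma,y) \notin D\} .
\end{equation}

Since $\Gamma$ is non-amenable, it carries a symmetric, finitely supported
probability measure $\mu_0$ of norm at most $1/10$ in the regular
representation. Let $S_j$ be finite symmetric sets containing $e$ and
increasing to $K \cup \Gamma$. Apply the construction to
$\mu_j = \frac{9}{10}\mu_0 + \frac{1}{10}|S_j|^{-1} 1_{S_j}$, with $\delta_j$
so small that $|S_j|^2 \sqrt{\delta_j} \to 0$. Then \eqref{E:K} and
\eqref{E:Gamma} give (3) and (4).
\end{proof}

\section{Location of Subgroups for Amenable Bases}\label{S:amenable}

We continue to assume that $A$, $B$ are amenable and $G$, $\Gamma$ are
non-amenable. We deduce the following theorem from Proposition \ref{P:eta}.

\begin{theorem}\label{T:dichotomy}
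Suppose that $\Sigma$ is ergodic and $K \not\preceq_\Sigma N$. Then there is a
$G \times \Gamma$-invariant set $\Omega \subset \Sigma$ with
$0 < n_\Gamma(\Omega) < \infty$ almost everywhere. In particular,
$G \preceq_\Sigma \Gamma$.
\end{theorem}

We first move the maps $\eta_j$ to $X$. Let $\mathcal{I}$ be the
$\sigma$-algebra of $N$-invariant subsets of $X$; it is preserved by $G$. Let
$\xi_j \colon X \to \ell^1(G)_+$ be the conditional expectation of $\eta_j|_X$
onto $\mathcal{I}$. Let $m_j = \nu(dx) \xi_j(x)(t)$ be the corresponding
measure on $X \times G$. Its first marginal is at most $4\nu$.

\begin{lemma}\label{L:xi}
Under the assumptions of Theorem $\ref{T:dichotomy}$, the following hold.
\begin{enumerate}
\item[(a)] For $g \in G$, put $\xi_j^g(x)(t) = \xi_j(g \cdot x)(tg^{-1})$. Then
\[
 \inf_D \limsup_j \int_X W_D(\xi_j(x), \xi_j^g(x)) \, d\nu(x) = 0 .
\]
\item[(b)] $\liminf_j m_j(X \times G) > 0$.
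\item[(c)] For $d \in G$, the maps $(x,t) \mapsto \alpha(d, t \cdot x)$ on the
spaces $(X \times G, m_j)$ form a tight family.
\item[(d)] $m_j\{(x,t) : \alpha(t,x) = \lambda\} \to 0$ for every
$\lambda \in \tGa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\lambda \in \tGa$, the function
$s \mapsto W_D(\eta_j(s), \eta_j(\lambda s))$ is $\tG$-invariant and bounded by
$8$. Write $\lambda = k\gamma$. Proposition \ref{P:eta} (3), (4) and Lemma
\ref{L:transfer} give
\begin{equation}\label{E:onX}
 \inf_D \limsup_j \int_X W_D(\eta_j(x), \eta_j(\lambda x)) \, d\nu(x) = 0 .
\end{equation}

(a) By boundedness, \eqref{E:onX} remains true with $\alpha(g,x)$ in place of
$\lambda$. We have $\eta_j(\alpha(g,x)x)(t) = \eta_j(g \cdot x)(tg^{-1})$. Now
take conditional expectations and use the convexity of $W_D$.

(b) Suppose that $\int_X \|\eta_j\| \to 0$ along a subsequence. By
\eqref{E:onX}, the same holds on each $\lambda X$. These sets cover $\Sigma$
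and $\|\eta_j\| \le 4$, so $\int_Y \|\eta_j\| \to 0$. This is a contradiction.

(c) It suffices to show that $m_j\{t \cdot x \in V\}$ is small, uniformly in
$j$, whenever $V \subset X$ has small measure. Let $v$ be the conditional
expectation of $1_V$ onto $\mathcal{I}$. For $\epsilon > 0$, the set
$\Omega = \tGa \{v > \epsilon\} \subset \Sigma$ is $N \times \tGa$-invariant,
and
\begin{align*}
 m_j\{t \cdot x \in V\}
 &= \int_X \sum_t \eta_j(x)(t) \, v(t \cdot x) \, d\nu \\
 &\le 4\epsilon\nu(X) + \int_X \sum_t \eta_j(x)(t) \, 1_\Omega(tx) \, d\nu .
\end{align*}
The last integrand is the restriction of a $\tG$-invariant function on
$\Sigma$, which is bounded by $4$ and has integral at most $4\nu(\Omega \cap Y)$
over $Y$. Since $\nu(\Omega \cap X) \le \nu(V)/\epsilon$, Lemma
\ref{L:transfer} and its mirror show that the last integral tends to $0$ with
$\nu(V)$, uniformly in $j$.

(d) The function $F_j(s) = \eta_j(s)(e)$ is $N$-invariant, and
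$\eta_j(s)(t) = F_j(ts)$. By Proposition \ref{P:eta} (1), (3), the $F_j$ are
uniformly bounded and form an almost $K$-invariant sequence of unit vectors in
$L^1(N \backslash \Sigma)$. Since $K \not\preceq_\Sigma N$, they tend to $0$
weakly in $L^2$. So $\int_{uY} F_j \to 0$ for each $u \in \tG$, and hence
$m_j(X \times \{t\}) = \int_{tX} F_j \to 0$ for each $t \in G$. The equation
$\alpha(t,x) = \lambda$ means $tx \in \lambda^{-1}X$, so it has finitely many
solutions $t$ for almost every $x$. As the first marginal of $m_j$ is at most
$4\nu$, assertion (d) follows.
\end{proof}

\begin{lemma}\label{L:average}
Let $\Lambda \subset \tGa$ be a subgroup, and let $\Phi_j$ be maps from $\tGa$
to the unit ball of $\ell^1(\tGa/\Lambda)$. Suppose that, for all
$\lambda_1, \lambda_2 \in \tGa$,
\[
 \int \| \Phi_j(\lambda_1 \alpha(t,x) \lambda_2^{-1})
 - \lambda_2 \Phi_j(\alpha(t,x)) \| \, dm_j(x,t) \to 0 .
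\]
Then the sequence $F_j(x) = \sum_t \xi_j(x)(t) \, \Phi_j(\alpha(t,x))$ is
almost $G$-invariant.
\end{lemma}

\begin{proof}
Fix $g \in G$. Put $\Psi(t) = \alpha(g,x) \Phi_j(\alpha(t,x))$ and
$\Psi'(t) = \Phi_j(\alpha(t,x) \alpha(g,x)^{-1})$. By the cocycle identity,
\[
 F_j(g \cdot x) - \alpha(g,x) F_j(x)
 = \sum_t \xi_j^g(x)(t) \Psi'(t) - \sum_t \xi_j(x)(t) \Psi(t) .
\]
Apply \eqref{E:transport} and integrate over $X$. The first term is controlled
by Lemma \ref{L:xi} (a). For the second, note that
\[
 \Psi'(dt) = \Phi_j\bigl(\alpha(d, t \cdot x) \, \alpha(t,x) \, \alpha(g,x)^{-1}\bigr).
\]
The two outer factors are tight, by Lemma \ref{L:xi} (c) and the bound on the
first marginal. So, for each fixed $D$, the integral of the second term tends
to $0$ by the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dichotomy}]
We first claim that the functions $\|\zeta(\alpha(t,x))\|$ on the spaces
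$(X \times G, m_j)$ form a tight family. Otherwise, along a subsequence, there
are $M_j \to \infty$ and $c > 0$ with
$m_j\{\|\zeta(\alpha(t,x))\| \ge M_j\} \ge c$. Put
\[
 \Phi_j(\lambda) = \frac{\zeta(\lambda)}{M_j + \|\zeta(\lambda)\|}
 \in \ell^1(\tGa/K) .
\]
Lemma \ref{L:array} (1) gives
$\|\Phi_j(\lambda_1 \lambda \lambda_2^{-1}) - \lambda_2 \Phi_j(\lambda)\|
\le 2\epsilon + 2C/M_j$ for all $\lambda$, where $\epsilon > 0$ is arbitrary.
So Lemma \ref{L:average} yields an almost $G$-invariant sequence of
non-negative elements of $L^1(K \backslash \Sigma)$, each of norm at least
$c/2$. This contradicts Lemma \ref{L:gap}, and the claim follows.

The claim, Lemma \ref{L:xi} (d) and the last assertion of Lemma \ref{L:array}
show that $m_j\{|\bar\alpha(t,x)| \le r\} \to 0$ for every $r$. They also show
that the maps $\kappa(\alpha(t,x))$ are tight. By Lemma \ref{L:array} (2), we
may now apply Lemma \ref{L:average} to
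$\Phi_j(\lambda) = \delta_{\kappa(\lambda)}$. We get an almost $G$-invariant
sequence $F_j \colon X \to \ell^1(\tGa/\Gamma)_+$ with
$\|F_j(x)\| = \|\xi_j(x)\|$.

Let $F$ be the weak limit in $L^2$ of a subsequence. It is $G$-invariant. By
tightness, $x \mapsto \|F(x)\|$ is the weak limit of the $N$-invariant
functions $\|\xi_j(x)\|$. It is therefore $\tG$-invariant. By ergodicity it is
constant, and by Lemma \ref{L:xi} (b) the constant is positive. The maximum
points of $F(x)$ form a non-empty finite subset of $\tGa/\Gamma$, which depends
$G$-equivariantly on $x$. These sets define a subset of
$\Gamma \backslash \Sigma$, whose preimage in $\Sigma$ is the required $\Omega$.
\end{proof}

\section{Measure Equivalence of the Acting Groups}\label{S:final}

We now prove the results of Section 2. One more lemma allows us to use Theorem
\ref{T:dichotomy} in both directions.

\begin{lemma}\label{L:cross}
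If $\Sigma$ is ergodic, $N \preceq_\Sigma K$ and $G \preceq_\Sigma \Gamma$,
then $K \preceq_\Sigma N$.
\end{lemma}

\begin{proof}
Choose partial embeddings $\Omega_1$ of $N$ into $K$ and $\Omega_2$ of $G$ into
$\Gamma$, with $n_K(\Omega_1)$ and $n_\Gamma(\Omega_2)$ bounded. The
$G \times \Gamma$-translates of $\Omega_1$ have the same properties and cover
$\Sigma$. So we may assume that $\Omega_1 \cap \Omega_2$ is non-null. Inside a
$\tGa$-orbit, a $K$-orbit and a $\Gamma$-orbit meet in exactly one point. Hence
$\Omega_1 \cap \Omega_2$ has finite measure, and it meets almost every
$G$-orbit in a finite set. Since $\Omega_2$ is $G$-invariant, the number
\[
 n_N(\Omega_1)(s) = |\{g \in G : gs \in \Omega_1\}|
\]
is finite and positive for almost every $s \in \Omega_1 \cap \Omega_2$. Now
apply the mirror of Lemma \ref{L:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:location}]
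Suppose that one of the bases, say $A$, is non-amenable. Proposition
\ref{P:nonamenable} gives $N \preceq_\Sigma K$. By Lemma \ref{L:gap}, the group
$K$ is non-amenable, and so is $B$. The mirror of Proposition
\ref{P:nonamenable} then gives (1).

Suppose next that $A$, $B$ are amenable. Amenability is invariant under measure
equivalence, so $G$ and $\Gamma$ are both non-amenable. Assume that (1) fails,
say $K \not\preceq_\Sigma N$. Theorem \ref{T:dichotomy} gives a
$G \times \Gamma$-invariant set $\Omega$ with $0 < n_\Gamma(\Omega) < \infty$.
By Lemma \ref{L:cross}, we have $N \not\preceq_\Sigma K$. So the mirror of
Theorem \ref{T:dichotomy} gives a $G \times \Gamma$-invariant set $\Omega'$
with $0 < n_G(\Omega') < \infty$.

We compare the two sets as in \cite[Section 7]{Sako}. Put
$\Omega_M = \Omega \cap \{n_\Gamma(\Omega) \le M\}$ and
$\Omega'_M = \Omega' \cap \{n_G(\Omega') \le M\}$, and let $e \neq a \in N$.
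The $\Gamma$-invariant sets
\[
 g(\Omega_M \cap a\Omega'_M) = \Omega_M \cap (gag^{-1}) \Omega'_M,
 \qquad g \in G,
\]
all have the same $\nu_\Gamma$-measure. There are infinitely many conjugates
$gag^{-1}$, and each point belongs to $a' \Omega'_M$ for at most $M$ elements
$a' \in N$. Since $\nu_\Gamma(\Omega_M) < \infty$, these sets are null. Letting
$M \to \infty$, we see that $\Omega \cap a\Omega'$ is null. As
$N\Omega' = \Sigma$, this gives $\Omega \subset \Omega'$, and by symmetry
$\Omega = \Omega'$. Thus $\Omega$ is a fundamental domain for $N$, and likewise
for $K$. Fundamental domains for $G$ and $\Gamma$ in $\Omega$ are then
fundamental domains for $\tG$ and $\tGa$ in $\Sigma$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We have $N \cong \bigoplus_\N A$ and $K \cong \bigoplus_\N B$. If $\tG$ is
amenable, then $G$, $\Gamma$, $N$, $K$ are all infinite and amenable, and
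\cite{OW} applies. Otherwise apply Theorem \ref{T:location} to an ergodic
coupling. In case (1), Proposition \ref{P:quotient} gives both conclusions. In
case (2), we have $G \ME \Gamma$, and $N \ME K$ holds because both groups are
infinite and amenable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:class}]
Necessity is Theorem \ref{T:main}. For sufficiency we use two facts from
\cite[Proposition 2.1 and Theorem 1.4]{TW}. First, if two groups have orbit
equivalent free actions preserving a probability measure, then so do their
wreath products with a given acting group. Second, $G \ME \Gamma$ implies
$C \wr G \ME C \wr \Gamma$ whenever $C$ is infinite amenable or has the form
$\bigoplus_\N C_0$. Together with \cite{OW}, these facts give (1).

For (2), it remains to see that $\bigoplus_\N A$ and $\bigoplus_\N B$ have
orbit equivalent free actions if they are measure equivalent. Take stably
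isomorphic orbit relations $\R_1$, $\R_2$ of free ergodic actions of these
groups. Then $\R_1 \times \R_0 \cong \R_2 \times \R_0$, where $\R_0$ is the
ergodic hyperfinite relation of type $\mathrm{II}_1$. The restricted infinite
powers $\R_i^\infty$ come from free actions of the same two groups. Splitting
off the full relation on two points from each factor shows that
$\R_i^\infty \cong \R_i^\infty \times \R_0 \cong (\R_i \times \R_0)^\infty$.
Hence $\R_1^\infty \cong \R_2^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:iterated}]
If two groups in the list were measure equivalent, repeated use of Theorem
\ref{T:main} would make $\F_2$ measure equivalent to a later group in the list.
That group has an infinite amenable normal subgroup, so its first
$\ell^2$-Betti number vanishes \cite{CG}. This vanishing is invariant under
measure equivalence \cite{Gaboriau}, and it fails for $\F_2$.
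\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} B. Awerbuch and D. Peleg, \emph{Sparse partitions}, Proc. 31st
IEEE Symposium on Foundations of Computer Science (1990), 503--513.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and
finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc.,
2008.

\bibitem{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group
cohomology}, Topology 25 (1986), 189--215.

\bibitem{CPS} I. Chifan, S. Popa and J. O. Sizemore, \emph{Some OE- and
$W^*$-rigidity results for actions by wreath product groups}, J. Funct. Anal.
263 (2012), 3422--3448.

\bibitem{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera,
\emph{Quantitative measure equivalence between amenable groups}, Ann. H.
Lebesgue 5 (2022), 1417--1487.

\bibitem{DD} C. Ding and D. Drimbe, \emph{Relative solidity for biexact groups
in measure equivalence}, arXiv:2503.24167.

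\bibitem{DKE} C. Ding and S. Kunnawalkam Elayavalli, \emph{Proper proximality
among various families of groups}, Groups Geom. Dyn. 18 (2024).

\bibitem{Erschler} A. Erschler, \emph{On isoperimetric profiles of finitely
generated groups}, Geom. Dedicata 100 (2003), 157--171.

\bibitem{Furman1} A. Furman, \emph{Gromov's measure equivalence and rigidity of
higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem{Furman2} A. Furman, \emph{Orbit equivalence rigidity}, Ann. of Math.
150 (1999), 1083--1108.

\bibitem{Gaboriau} D. Gaboriau, \emph{Invariants $\ell^2$ de relations
d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. 95
(2002), 93--150.

\bibitem{Gromov} M. Gromov, \emph{Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{Ioana} A. Ioana, \emph{Rigidity results for wreath product
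$\mathrm{II}_1$ factors}, J. Funct. Anal. 252 (2007), 763--791.

\bibitem{IM} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and
rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 109--139.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on
discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{MS} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and
bounded cohomology}, Ann. of Math. 164 (2006), 825--878.

\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Ergodic theory of amenable
group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980), 161--164.

\bibitem{Popa} S. Popa, \emph{On the superrigidity of malleable actions with
spectral gap}, J. Amer. Math. Soc. 21 (2008), 981--1000.

\bibitem{Sako} H. Sako, \emph{Measure equivalence rigidity and bi-exactness of
groups}, J. Funct. Anal. 257 (2009), 3167--3202. Numbering follows
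arXiv:0901.3376.

\bibitem{TD} R. Tucker-Drob, \emph{Invariant means and the structure of inner
amenable groups}, Duke Math. J. 169 (2020), 2571--2628.

\bibitem{TW} R. Tucker-Drob and K. Wr\'obel, \emph{Measurable splittings and
the measured group theoretic structure of wreath products}, arXiv:2410.11754.

\bibitem{Zhao} Y. Zhao, \emph{A proof of Popa's conjecture on Cartan
subalgebras in Bernoulli crossed products}, arXiv:2612.20870.

\end{thebibliography}

\end{document}
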